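\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsfonts,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\sO}{\mathcal O}
\newcommand{\sG}{\mathcal G}
\newcommand{\sI}{\mathcal I}
\newcommand{\sM}{\mathcal M}
\newcommand{\sP}{\mathcal P}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Fr}{\operatorname{Fr}}

\begin{document}

\title{Growth of the periodic points of a self map in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

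\begin{abstract}
We determine the growth of the number of distinct periodic points of a cohomologically hyperbolic rational self map, in any dimension and any characteristic. The proof rests on Siu's inequality, applied to the jets of the iterates, and on a non-archimedean closing lemma.
\end{abstract}

\maketitle

\section{Introduction}

Let $f:X\dashrightarrow X$ be a dominant rational self map of a normal projective variety of dimension $d\geq1$ over an algebraically closed field $k$, with dynamical degrees $\lambda_0=1,\lambda_1,\dots,\lambda_d$. The map is \emph{cohomologically hyperbolic} if one of these numbers, $\lambda=\lambda_s$, exceeds all the others. Over $\mathbb C$, Guedj conjectured that such a map has about $\lambda^n$ points of period $n$ (\cite{Guedj}), and pluripotential theory confirms this for several classes of maps (for example \cite{DNT1}, \cite{LZ}). In positive characteristic those methods are unavailable, and there is a further obstacle. Every non-zero multiplier in $\overline{\F}_p$ is a root of unity, so periodic points acquire multiplicities, and a single point can absorb almost all of the Lefschetz number.

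Bridy studied this phenomenon for dynamically affine maps of the line (\cite{Bridy}). For endomorphisms of algebraic groups over $\overline{\F}_p$, Byszewski, Cornelissen and Houben found an exact formula for the number of distinct periodic points (\cite{BCH}). They deduced that the periodic orbits obey an analogue of Chebyshev's bounds for primes, although the analogue of the prime number theorem can fail. Their arguments depend on the group law. For a general cohomologically hyperbolic map, Xie proved that the periodic points are Zariski dense (\cite{Xie}). Here we count them.

For an open set $U$ on which $f$ is defined, let $\Per_n(U)$ be the fixed scheme of $f^n$ on $\{x: x,f(x),\dots,f^{n-1}(x)\in U\}$. Let $P_n(f)$ be the number of isolated points of this scheme, \emph{without multiplicity}, when $U$ is the whole domain of $f$. We say that a statement holds for \emph{almost all} $n$ if the exceptions have Banach density zero. This means that their proportion in an interval tends to zero, uniformly, with increasing length of the interval.

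\begin{thm}\label{main_intro}
Suppose that $f$ is cohomologically hyperbolic. There is a continuous function $c:\widehat{\Z}\to\mathbb R_{\geq0}$ with the following properties.
\begin{enumerate}
\item For every $\epsilon>0$, we have $|P_n(f)/\lambda^n-c(n)|<\epsilon$ for almost all $n$.
\item There is an integer $n_1\geq1$ such that $c(n)>0$ for every positive multiple $n$ of $n_1$.
\end{enumerate}
\end{thm}

The map need not be separable, and no resolution of singularities is used. In positive characteristic $c$ can be non-constant and can have zeros (Example \ref{additive}). The hyperbolicity cannot be dropped (Example \ref{product}).

Let $\pi_f(n)$ be the number of periodic orbits of some length $m\leq n$ that are isolated among the points of period $m$. The theorem gives bounds of Chebyshev type, with no exceptional set.

\begin{cor}\label{chebyshev_intro}
If $f$ is cohomologically hyperbolic, there is $C>0$ such that
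\[
C^{-1}\lambda^n/n\leq\pi_f(n)\leq C\lambda^n/n
\]
for all large $n$. Moreover $\limsup_n P_n(f)^{1/n}=\lambda$.
\end{cor}

Over a finite field, composing with the Frobenius makes every high iterate cohomologically hyperbolic. The largest dynamical degree of an arbitrary dominant rational map can therefore be read off from point counts (Corollary \ref{twist}).

The proof detects multiplicities on the Zariski closure of the jets of the iterates (Definition \ref{jets}). Hyperbolicity forces the middle of a long orbit to have small degree. Siu's inequality then determines the limiting numerical class of the graphs inside this closure (Lemma \ref{equidistribution}), and a closing lemma converts intersection numbers into periodic points of bounded multiplicity (Lemma \ref{closing}). The limit is non-zero because the closure is flat over a periodic point that can be chosen independently of the order of the jets (Proposition \ref{flat}).

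Recently Li posed the problem of finding the growth rate of $P_n(f)$ over any algebraically closed field (\cite{Li}). That paper extends the upper bound of Dinh--Nguyen--Truong (\cite{DNT2}) to all characteristics, and proves $P_n(f)\sim\lambda^n$ for birational surface maps with $\lambda>1$ in characteristic zero. Corollary \ref{chebyshev_intro} solves the problem for all cohomologically hyperbolic maps. Our concern is positive characteristic, although the proof does not depend on the characteristic. We do not compute the function $c$, and we do not address the ergodic parts of Guedj's conjecture.

\section{Some consequences of cohomological hyperbolicity}\label{consequences}

This section collects the degree estimates that we need, and reduces the count to a small open set. Until Corollary \ref{twist}, the map $f$ is cohomologically hyperbolic. The letter $C$ denotes a positive constant whose value may change from line to line.

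A \emph{divisor} on a variety means a Cartier divisor on a normal projective birational model, identified with its pullbacks to higher models. For a nef and big divisor $L$ on $X$, put $L_j=(f^j)^*L$ and $\deg_i(f^n)=L_n^iL_0^{d-i}$. Then $\lambda_i=\lim_n\deg_i(f^n)^{1/n}$. We use the following results.

\begin{enumerate}
\item[(a)] (Siu's inequality, \cite{Laz}, Theorem 2.2.15, valid over any field.) If $A,B$ are nef $\mathbb Q$-divisors on an integral projective scheme of dimension $n$ and $A^n>nA^{n-1}B$, then $A-B$ is big.
\item[(b)] (\cite{Dang}.) If $A$ is nef, $B$ is nef and big, and $\Pi$ is a product of $d-i$ nef divisors on $X$, then $(A^i\Pi)(B^d)\leq C(A^iB^{d-i})(B^i\Pi)$, with $C$ depending only on $d$.
\item[(c)] (\cite{Hu}, Theorem 1.5; trivial if $s=d$.) The sequence $\deg_s(f^n)/\lambda^n$ has a finite positive limit.
\end{enumerate}

The next two lemmas are essentially due to Xie (\cite{Xie}), and the lifting argument in the second goes back to Fakhruddin (\cite{Fak}). We include proofs of the forms that we use.

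\begin{lem}\label{decay}
\begin{enumerate}
\item $(L_0+\dots+L_N)^d\leq\lambda^N\exp(o(N))$.
\item There is $l\geq1$ such that $L_{2l}+L_0-3L_l$ is big.
\item There are $C>0$ and $0<\rho<1$ such that, for $0\leq j\leq n$ and every product $\Pi$ of $d-1$ nef divisors,
\[
L_j\Pi\leq C(\rho^j+\rho^{n-j})(L_0+L_n)\Pi .
\]
\end{enumerate}
\end{lem}

\begin{proof}
By (b), $L_m^i\Pi\leq C\deg_i(f^{m-m'})L_{m'}^i\Pi$ for $m\geq m'$. Applying this for $i=1,\dots,d$ in turn gives
\[
L_{m_1}\cdots L_{m_d}\leq C\prod_{i=1}^d\deg_i(f^{m_i-m_{i+1}}),\qquad m_1\geq\dots\geq m_d\geq m_{d+1}=0.
\]
This implies (1). Since $\lambda_i\lambda_{i+1}<\lambda^2$ for all $i$, it also gives $(L_{2l}+L_0)^{d-1}L_l=o(\lambda^{2l})$. As $(L_{2l}+L_0)^d\geq\deg_s(f^{2l})$, part (2) follows from (a) and (c).

Put $h_j=L_j\Pi$. Pulling (2) back by $f^j$ gives $3h_{j+l}\leq h_j+h_{j+2l}$. Likewise $h_{j\pm1}\leq Ch_j$, because $CL_0-L_1$ and $CL_1-L_0$ are big. Choose $\rho<1$ with $\rho^l+\rho^{-l}=3$. On a progression $j_0,j_0+l,\dots,j_1$, the maximum principle gives $h_j\leq\rho^{j-j_0}h_{j_0}+\rho^{j_1-j}h_{j_1}$. Taking the maximal progression in $[0,n]$ through $j$ proves (3).
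\end{proof}

\begin{lem}\label{existence}
For every sufficiently small dense open set $U$, all the schemes $\Per_n(U)$ are finite, and at least one is non-empty.
\end{lem}

\begin{proof}
Take $L$ ample, a model on which $f^l$ and $f^{2l}$ are morphisms, and a non-zero section of a multiple of $L_{2l}+L_0-3L_l$. Let $U$ be a smooth open set in the domain of $f$, over which the model is an isomorphism and the section does not vanish. Suppose that $\Per_n(U)$ contains a curve. The degrees $h_j$ of $L_j$ on its completion are positive and periodic in $j$, and satisfy $3h_{j+l}\leq h_j+h_{j+2l}$. Summing over a period gives a contradiction.

Spread these data out over a finitely generated subring of $k$. After localizing, the fibres of $U$ are smooth and geometrically irreducible, $f$ is dominant on them, and the preceding argument applies in each fibre. Consider a fibre over a finite field. By Hrushovski's theorem (\cite{Hru}, \cite{Var}), a geometrically irreducible correspondence dominating both factors meets the graph of every high power of the Frobenius. So $f(x)=\Fr^m(x)$ for some $x$ in this fibre of $U$. Then $f^j(x)=\Fr^{jm}(x)$ for all $j$, and $x$ is periodic with orbit in $U$.

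Near $x$, the relative fixed scheme is cut out by $d$ equations and has finite fibres. It is therefore flat over the base, and its generic fibre is non-empty.
\end{proof}

Write $\sigma$ for the endomorphism $f^*$ of $k(X)$.

\begin{lem}\label{constants}
\begin{enumerate}
\item If $h\in k(X)^*$ and $\sigma(h)/h\in k^*$, then $h$ is constant.
\item For each $m_0$, the graphs of the $f^m$ with $m\geq m_0$ have dense union in $X\times X$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $h$ is not constant. Extracting $p$-th roots, we may assume $dh\neq0$. By Lemma \ref{existence} there is an isolated point of some period $n$ at which $h$ is invertible and $dh\neq0$. Then $\sigma^n(h)=h$. Using $h$ as a local coordinate, we see that the fixed scheme is cut out by $d-1$ equations, which is absurd.

If (2) fails, there are $k$-linearly independent $u_i\in k(X)$ and a non-zero vector $(\xi_i)$ over $k(X)$ with $\sum\xi_i\sigma^m(u_i)=0$ for all large $m$. The space of all such vectors is stable under $\sigma$, so its reduced echelon basis is fixed by $\sigma$. By (1) this basis has entries in $k$, contradicting the independence of the $u_i$.
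\end{proof}

Let $a$ be an isolated point of period $n$, and let $m_a$ be the length of the fixed scheme at $a$. On a normal model where the ideal of that scheme becomes $\sO(-E)$, the sum
\begin{equation}\label{samuel}
\sum_{F\mapsto a}\ord_F(E)\,\bigl(F\cdot(-E)^{d-1}\bigr)
\end{equation}
over the prime divisors above $a$ is the Samuel multiplicity of the ideal (\cite{Fulton}, Section 4.3). It is positive. It equals $m_a$ if $X$ is smooth at $a$, since the ideal then has $d$ generators.

\begin{lem}\label{shrink}
Let $U$ be a smooth open set as in Lemma \ref{existence}. Then
\[
\sum_{a\in\Per_n(U)}m_a=O(\lambda^n),\qquad P_n(f)=\#\Per_n(U)+O(n\rho^{n/2}\lambda^n).
\]
\end{lem}

\begin{proof}
Take $L$ very ample, and a model on which $f,\dots,f^n$ are morphisms and the pullback $E$ of the diagonal by $(\mathrm{id},f^n)$ is a divisor. Then $M=L_0+L_n-E$ is base point free. By \eqref{samuel}, the first sum is at most $EM^{d-1}\leq(L_0+L_n)^d=O(\lambda^n)$.

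Choose a member $Z$ of some $|bL|$ containing $X\setminus U$, and put $j=\lfloor n/2\rfloor$. Above each isolated point $a$ with $f^j(a)\in Z$ there is a component $F$ of $(f^j)^*Z$ with $FM^{d-1}\geq1$. By Lemma \ref{decay}, the number of these points is at most $bL_jM^{d-1}=O(\rho^{n/2}\lambda^n)$. Every isolated orbit that leaves $U$ contains one of them.
\end{proof}

\section{A variety of jets associated to a self map}\label{jet_section}

We now construct the variety on which the count takes place, and prove that it is flat over most periodic points.

Neither $P_n(f)$ nor $\lambda$ changes under extension of algebraically closed fields. We therefore assume that $k$ is the algebraic closure of a finitely generated field.

Choose a dense affine open set $V$ with an \'etale map $z:V\to\mathbb A^d$. Choose a principal open set $U_0\subset V$ as in Lemma \ref{existence}, such that $f:U_0\to V$ is a flat morphism. Put
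\[
U_m=\{x:x,f(x),\dots,f^m(x)\in U_0\},\qquad O=\bigcup_m\sO(U_m),\qquad\Omega=\operatorname{Spec}O .
\]
Then $O$ is a localization of $\sO(V)$, and $f:\Omega\to\Omega$ is flat and quasi-finite. By Lemma \ref{existence}, $\Omega(k)$ is dense in $X$.

Fix $K\geq1$, and let $\sP=O[t]/(t)^{K+1}$ with $t=(t_1,\dots,t_d)$. Let $T(t)$ be the Taylor series of $z\circ f$ in the coordinates $z$, with its constant term removed. Pullback of jets by $f$ is the $\sigma$-linear ring endomorphism
\[
\varphi\Bigl(\sum c_\alpha t^\alpha\Bigr)=\sum\sigma(c_\alpha)T(t)^\alpha
\]
of $\sP$. Its matrix is not invertible when $f$ is inseparable, so we extract an invertible part.

Let $\sM$ be a finite free $O$-module with a $\sigma$-linear endomorphism $\varphi$. A \emph{stable image} of $\sM$ is a $\varphi$-stable free direct summand, on which $\varphi$ has an invertible matrix, and which contains $\varphi^m(\sM)$ for some $m$. Over $k(X)$ such a subspace always exists, since the spans of the $\varphi^m(\sM)$ decrease. We shrink $U_0$, independently of $K$, so that $(t)/(t)^2$ has a stable image. Let $J\in\GL_{d_0}(O)$ be the matrix of $\varphi$ on it. We allow $d_0=0$.

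\begin{lem}\label{stable}
The module $\sP$ has a stable image $\sI$, which is a subalgebra. It has a basis $\omega=(\omega_1,\dots,\omega_\nu)$ with $\varphi(\omega)=\omega A$, where $A\in\GL_\nu(O)$ is block triangular with diagonal blocks $\Sym^jJ$, $0\leq j\leq K$.
\end{lem}

\begin{proof}
Each $(t)^j/(t)^{j+1}$ has a stable image with matrix $\Sym^jJ$. It remains to treat an extension $\sM$ of $\sM''$ by $\sM'$, where these have stable images $\sI''$ and $\sI'$. Lift a basis of $\sI''$ to elements $w_i\in\sM$, and take $m$ with $\varphi^m(\sM')\subset\sI'$. The $\varphi^m(w_i)$ map to a basis of $\sI''$, and together with $\sI'$ they span a stable image of $\sM$. Finally $\sI$ is the span of $\varphi^m(\sP)$ for large $m$, hence a subalgebra.
\end{proof}

\begin{defn}\label{jets}
For an invertible matrix $A\in\GL_\nu(O)$, put $A_m=A\,\sigma(A)\cdots\sigma^{m-1}(A)$. Let $\Gamma_m\subset\Omega\times\Omega\times\GL_\nu$ be the image of $x\mapsto(x,f^m(x),A_m(x))$, and let
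\[
\sG(A)=\bigcap_{m_0}\ \overline{\bigcup_{m\geq m_0}\Gamma_m},
\]
with its reduced structure.
\end{defn}

For the matrix of Lemma \ref{stable}, this is a variant of Malgrange's Galois groupoid (see \cite{CD}). Dimensions of closed subsets will refer to their closures in $V\times V\times\GL_\nu$. The maps
\[
\tau_1(x,y,g)=(f(x),y,A(x)^{-1}g),\qquad\tau_2(x,y,g)=(x,f(y),gA(y))
\]
send $\Gamma_m$ dominantly to $\Gamma_{m-1}$ and $\Gamma_{m+1}$ respectively.

\begin{lem}\label{components}
The irreducible components of $\sG(A)$ can be numbered $G_j$, $j\in\Z/\mu$, so that the following hold.
\begin{enumerate}
\item $\tau_1(G_j)\subset G_{j-1}$, $\tau_2(G_j)\subset G_{j+1}$, and $\Gamma_m\subset G_m$ for all $m\geq0$.
\item The $G_j$ dominate $\Omega\times\Omega$ and have a common dimension $2d+r$.
\item If $Z\subsetneq G_j$ is closed, then $\Gamma_m\not\subset Z$ for almost all $m$.
\end{enumerate}
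\end{lem}

\begin{proof}
By noetherianity, $\sG(A)$ is the closure of $\bigcup_{m\geq m_0}\Gamma_m$ for every large $m_0$. So $\tau_2$ maps it dominantly to itself and permutes its components. The cycle of a component containing $\Gamma_{m_0}$ contains all later $\Gamma_m$, so the permutation is cyclic. We may thus take $G_j$ to be the closure of the $\Gamma_m$ with $m\equiv j$ and $m$ large. This gives the inclusions for $\tau_1$ and $\tau_2$, and applying $\tau_1$ gives $\Gamma_m\subset G_m$ for small $m$ too. Part (2) follows from Lemma \ref{constants}, since $\tau_2$ is quasi-finite and lies over $\mathrm{id}\times f$.

For a continuous self map of a noetherian space, the times at which an orbit visits a closed set form a finite union of arithmetic progressions and a set of Banach density zero (\cite{BGT}). Apply this to $\tau_2$ and the generic point of $\Gamma_0$. An infinite progression would imply that finitely many of the sets $\overline{\tau_2^i(Z)}$ cover $\sG(A)$. Their dimension is too small, and (3) follows.
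\end{proof}

We need a version of Cantat's theorem on invariant hypersurfaces (\cite{Cantat}) that allows inseparable maps. The argument by class groups and units is in the spirit of \cite{BRS}.

\begin{lem}\label{hypersurfaces}
There is a closed set $Z_0\subsetneq V$ containing the support of every effective Cartier divisor $D$ on the scheme $\Omega$ with $f^*D=D$.
\end{lem}

\begin{proof}
Let $\overline D$ be the closure of $D$ in $V$. By flatness, each component of $f^*\overline D$ in $U_0$ dominates a component of $\overline D$, so its generic point lies in $\Omega$. Hence $f^*\overline D=\overline D$ on $U_0$. Choose a finitely generated field $k_0$, with algebraic closure $k$, over which $f,V,U_0$ are defined. A multiple of the sum of the conjugates of $\overline D$ is defined over $k_0$ and satisfies the same equation.

It suffices to show that the Cartier divisors on $V_{k_0}$ satisfying this equation form a finitely generated group. The group $\operatorname{Pic}(V_{k_0})$ is finitely generated, by Roquette's theorem (see \cite{Kahn}), so we need only consider principal divisors $\operatorname{div}(h)$. For these, $\sigma(h)/h$ is a unit on $U_0$. The group $\sO(U_0)^*/k^*$ is finitely generated, and by Lemma \ref{constants} the class of $\sigma(h)/h$ in it determines $h$ up to a constant.
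\end{proof}

\begin{prop}\label{flat}
There is a dense open set $U'\subset U_0$, independent of $K$, with the following property. If $A$ is the matrix of Lemma \ref{stable} and $a,b\in\Omega(k)\cap U'$, then $\sG(A)\to\Omega\times\Omega$ is flat at every point over $(a,b)$.
\end{prop}

\begin{proof}
Let $G'$ be the closure in $V\times V\times\GL_{d_0}$ of a component of $\sG(J)$. It is faithfully flat over a dense open set $W_0\subset V\times V$. Put $U'=(U_0\cap\mathrm{pr}_1(W_0))\setminus Z_0$.

Let $R=O\otimes_kO$, and let $I\subset R\otimes\sO(\GL_\nu)$ be the ideal of $\sG(A)$. By Lemma \ref{components}, $I$ is stable under $\tau_1^*$ and $\tau_2^*$, and the quotient is torsion free over $R$. The ring $\sO(\GL_\nu)$ is a filtered union of finite dimensional representations $\mathsf V$ of $\GL_\nu\times\GL_\nu$. It suffices to show that each $I\cap(R\otimes\mathsf V)$ is a subbundle near $(a,b)$.

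If this module has rank $i$, let $\Lambda\subset R\otimes\bigwedge^i\mathsf V$ be the saturation of its Pl\"ucker line. We must show that $\Lambda$ is a subbundle near $(a,b)$. Since $R$ is regular, $\Lambda$ is invertible. The maps $\tau_1^*$ and $\tau_2^*$ are semilinear over the flat maps $f\times\mathrm{id}$ and $\mathrm{id}\times f$, and have invertible matrices. They therefore identify each of the two pullbacks of $\Lambda$ with $\Lambda$. The same holds for any saturated stable line.

Let $\mathsf H$ be the group of pairs $(h,g)$, where $h\in\GL_{d_0}$ and $g$ is block triangular with diagonal blocks $\Sym^jh$. The kernel of $\mathsf H\to\GL_{d_0}$ is unipotent. So $\bigwedge^i\mathsf V$ has an $\mathsf H\times\mathsf H$-stable filtration whose graded pieces are representations of $\GL_{d_0}\times\GL_{d_0}$. The smallest step containing $\Lambda$ gives an equivariant injection $\Lambda\to R\otimes\mathsf V_0$, for one such representation $(\mathsf V_0,\chi)$. Let $\Lambda_0$ be the saturation of the image. The image is $\Lambda_0(-D)$, where $D$ is effective and equals its pullbacks by $f\times\mathrm{id}$ and $\mathrm{id}\times f$. It is enough to show that $(a,b)\notin D$ and that $\Lambda_0$ is a subbundle near $(a,b)$.

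Suppose that $(a,b)\in D$. Since $a\notin Z_0$, Lemma \ref{hypersurfaces} forces $\Omega\times\{b\}\subset D$. Since $b\notin Z_0$, it then forces $\{a'\}\times\Omega\subset D$ for every $a'\in\Omega(k)$. This contradicts the density of $\Omega(k)$.

Let $w:X\times X\dashrightarrow\mathbb P(\mathsf V_0)$ be the rational map defined by $\Lambda_0$. Stability means that
\[
w(x,y)=\chi(J_m(x),J_{m'}(y))\,w(f^m(x),f^{m'}(y))\qquad\text{for all }m,m'.
\]
By density, $w(x,y)=\chi(h,h')w(x',y')$ as rational maps of $((x,x',h),(y,y',h'))\in G'\times G'$. Choose $(a',b')$ in the domain of $w$ with $(a,a'),(b,b')\in W_0$, and a point of $G'\times G'$ above these two pairs. At this point the right side is a morphism, and the projection to $(x,y)$ is flat. The base ideal of $w$ at $(a,b)$ thus becomes principal after a flat local extension, so it is principal. Hence $w$ is a morphism at $(a,b)$, as required.
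\end{proof}

\section{The number of periodic points}\label{count_section}

We first count the points of multiplicity at most $K$, and then let $K$ grow. The first lemma is a geometric form of Yuan's use of Siu's inequality in the equidistribution of small points (\cite{Yuan}).

\begin{lem}\label{equidistribution}
Let $Y$ be a projective variety of dimension $d+e$, with $e\geq1$. Let $S$ be a nef divisor and $H$ a base point free divisor on $Y$. Let $\mathcal D$ be a finite set of base point free divisors $D$ with $C_0H-D$ effective. Let $\epsilon>0$, and suppose that
\[
S^eH^d>0,\qquad S^{e-j}H^{d+j}\leq\epsilon\,S^eH^d\quad(1\leq j\leq e).
\]
Then there is a closed set $Z\subsetneq Y$ with the following property. If $\Gamma\not\subset Z$ is a subvariety of dimension $d$ with $\Gamma H^d>0$ and $\Gamma SH^{d-1}\leq\epsilon\,\Gamma H^d$, then
\[
\left|\frac{\Gamma D_1\cdots D_d}{\Gamma H^d}-\frac{S^eD_1\cdots D_d}{S^eH^d}\right|\leq C\epsilon\qquad(D_i\in\mathcal D),
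\]
where $C$ depends only on $C_0,d,e$.
\end{lem}

\begin{proof}
Write $\gamma(\cdot)$ and $\langle\cdot\rangle$ for the two quotients. By multilinearity, we may replace $\mathcal D$ by the set consisting of $H$ and the divisors $D+H$, and increase $C_0$ by one. Include the supports of the $C_0H-D$ in $Z$. Both quotients then lie in $[1,C_0^d]$.

Let $\Pi$ be a product of $d-1$ members of $\mathcal D$. The incidence variety $\mathcal Y$ of the corresponding linear systems is a product of projective bundles over $Y$. Its generic fibre $Y'$ over the product of these systems is therefore integral, of dimension $e+1$. For $D,D'\in\mathcal D$ we have
\[
(S+D)^{e+1}\Pi\geq(e+1)S^eD\Pi,\qquad(S+D)^eD'\Pi\leq S^eD'\Pi+C\epsilon\,S^eH^d .
\]
By Siu's inequality, $S+D-tD'$ is big on $Y'$ for some rational $t\geq\langle D\Pi\rangle/\langle D'\Pi\rangle-C\epsilon$.

Take an effective member of a multiple of this divisor, and its closure in $\mathcal Y$. Add to $Z$ the proper closed set of points of $Y$ whose whole fibre lies in this closure. If $\Gamma\not\subset Z$, the integral curve cut out by $\Gamma$ on $Y'$ is not contained in the chosen member. Hence $\gamma(S\Pi)+\gamma(D\Pi)\geq t\gamma(D'\Pi)$. As $\gamma(S\Pi)\leq C\epsilon$, we obtain
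\[
\gamma(D\Pi)/\langle D\Pi\rangle\geq\gamma(D'\Pi)/\langle D'\Pi\rangle-C\epsilon .
\]
Do this for all $\Pi,D,D'$. The ratio $\gamma(\cdot)/\langle\cdot\rangle$ then changes by at most $C\epsilon$ when one factor is replaced, and it equals $1$ on $H^d$.
\end{proof}

We return to the notation of Section \ref{jet_section}, with $K$ fixed. Take $U=U_m$ with $m$ so large that $\omega$, $A^{\pm1}$, the multiplication of $\sI$ and a linear projection $\sP\to\sI$ have coefficients in $\sO(U)$. Note that $\Per_n(U)=\Per_n(U_0)$. Fix a tuple $u$ of generators of $\sO(U)$ that includes $z$.

For $x\in U$ and $g\in\GL_\nu$, consider the linear map
\begin{equation}\label{linear}
\sI_x^{\oplus\nu}\to\sI_x,\qquad(c_j)\mapsto\sum_jc_j\cdot\bigl(\omega(x)(g-1)\bigr)_j .
\end{equation}
Let $\Psi(x,g)$ be the tuple of its minors of size $\nu-K$, with $\Psi=(1)$ if $\nu\leq K$. Such minors are used in \cite{BN} to bound the number of zeros of holomorphic maps. For $a\in\Per_n(U)$ we claim that
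\begin{equation}\label{criterion}
m_a\leq K\iff\Psi(a,A_n(a))\neq0 .
\end{equation}
Indeed, let $\gamma$ be the endomorphism of $\sP_a=\sO_{X,a}/\mathfrak m_a^{K+1}$ induced by $f^n$. Then $\sP_a$ is the direct sum of $\sI_a$ and the kernel of a high power of $\gamma$. This kernel is an ideal on which $\gamma-1$ is bijective. So the cokernel of \eqref{linear} at $(a,A_n(a))$ is the local ring of $\Per_n(U)$ modulo $\mathfrak m_a^{K+1}$. By Nakayama's lemma, it has dimension at most $K$ exactly when $m_a\leq K$.

Let $x_0\in U(k(X))$ be the generic point, and put $x_j=f^j(x_0)$. The valuation of a tuple means the minimum of the valuations of its entries.

\begin{lem}\label{closing}
There is an integer $\kappa\geq1$ such that the following holds for all large $n$. Let $v$ be a discrete valuation of $k(X)$ trivial on $k$. Put
\[
\beta_j=\max(0,-v(u(x_j))),\quad\psi=\Psi(x_0,A_n(x_0)),\quad\eta=v(u(x_0)-u(x_n)).
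\]
If $\eta>\kappa\bigl(\sum_{j=0}^n\beta_j+\max(0,v(\psi))\bigr)$, then $v$ is centred at a point $a\in\Per_n(U)$ with $m_a\leq K$.
\end{lem}

\begin{proof}
Extend $v$ to a complete algebraically closed field $\mathbb K$. Take for $\kappa$ a large square, and put $\beta=\eta/\kappa$ and $\theta=\sqrt\kappa\,\beta$. Constants in this proof are independent of $n$, $v$ and $\kappa$.

\emph{Taylor series.} For $\phi\in\sO(U)$ and $\alpha\neq0$, the coefficient of $t^\alpha$ in the Taylor series of $\phi$ is a polynomial in $u$ of degree at most $C_\phi|\alpha|$. To see this, present $\sO(U)$ over $k[z]$ by as many equations as variables, with invertible Jacobian. The increment $w(t)$ of these variables satisfies $w=B(t,w)$, where $B$ is a polynomial over $\sO(U)$ with no constant term and no term of degree one in $w$ alone. By induction, the coefficient of $t^\alpha$ in $w$ has degree at most $2|\alpha|-1$ in the coefficients of $B$.

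At $x_j$ the coefficient of $t^\alpha$ therefore has valuation at least $-C_\phi\beta_j|\alpha|$. Composing $n$ series, we see that the Taylor series $T_n(t)$ of $z\circ f^n-z(x_n)$ at $x_0$ has coefficients of valuation at least $-C\beta|\alpha|$. For $v(t)\geq\theta$ all these series converge. They define a point $x_0+t\in U(\mathbb K)$ with coordinates $z(x_0)+t$, whose first $n$ iterates lie in $U$, and
\[
f^n(x_0+t)=x_n+T_n(t).
\]
The differences $u(x_0+t)-u(x_0)$ and $u(x_n+T_n(t))-u(x_n)$ have valuation at least $\theta-C\beta$. Put $\Phi(t)=T_n(t)-t$.

\emph{An equation for each variable.} Let $g=A_n(x_0)$, so that $v(g)\geq-C\beta$. For large $n$, the component $T_{n,i}$ lies in $\sI_{x_0}$ modulo $(t)^{K+1}$. Choose a minor in $\psi$ of valuation at most $\beta$. Its columns span a subspace of $\sI_{x_0}$ of codimension at most $K$. This subspace contains $Q_i(T_{n,i})$ for some non-zero polynomial $Q_i$ of degree at most $K$, which we scale so that its coefficients have minimal valuation $0$. By Cramer's rule, $Q_i(T_{n,i})$ is the image under \eqref{linear} of a vector of valuation at least $-C\beta$.

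Modulo $(t)^{K+1}$ we have $\omega(x_0)g=\omega(x_n)\circ T_n$, and so
\[
\omega(x_0)(g-1)=\bigl(\omega(x_n)\circ T_n-\omega(x_n)\bigr)+\bigl(\omega(x_n)-\omega(x_0)\bigr).
\]
The first bracket lies in the ideal $(\Phi)$, as does $Q_i(T_{n,i})-Q_i(t_i)$. The second has valuation at least $\eta-C\beta$. We obtain an identity of power series
\begin{equation}\label{identity}
Q_i(t_i)=\sum_jc_{ij}\Phi_j+R_i+R_i' .
\end{equation}
Here $c_{ij}$ and $R_i$ are polynomials of degree at most $K$, with coefficients of valuation at least $-C\beta$ and $\eta-C\beta$ respectively. The remainder $R'_i$ lies in $(t)^{K+1}$, and its coefficient of $t^\alpha$ has valuation at least $-C\beta|\alpha|$.

\emph{Solving the equation.} Let $\mathcal B$ be the Tate algebra of the $d$-dimensional polydisc $v(\zeta)\geq\eta$. Let $\mathcal A$ be the Tate algebra of the polydisc $v(t)\geq\theta$, $v(\zeta)\geq\eta$, modulo the $d$ equations $\Phi(t)=\zeta$. On this polydisc $Q_i(t_i)$ has Gauss valuation at most $K\theta$, while $\sum_jc_{ij}\zeta_j+R_i+R'_i$ has Gauss valuation at least
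\[
\min\bigl(\eta-C\beta,\ (K+1)(\theta-C\beta)\bigr)>K\theta
\]
for large $\kappa$. Rescale to the unit polydisc. By \eqref{identity}, for each $i$ the defining ideal contains an element of norm one whose reduction is a monic polynomial in $t_i$ of degree at most $K$. By completeness, $\mathcal A$ is generated as a $\mathcal B$-module by $K^d$ monomials.

The origin is a point of $\mathcal A$, so $\dim\mathcal A\geq d$ by Krull's theorem. Hence the finite map $\mathcal B\to\mathcal A$ is injective. It follows that $\Phi(t)=z(x_0)-z(x_n)$ has a solution with $v(t)\geq\theta$, of multiplicity at most $K^d$.

\emph{The centre.} Put $a=x_0+t$. Then $z(f^n(a))=z(a)$ and $v(u(f^n(a))-u(a))\geq\theta-C\beta$. The diagonal is open and closed in $U\times_{\mathbb A^d}U$, so some fixed function on $U\times U$ equals $1$ on the diagonal and $0$ on the other components. For large $\kappa$, its value at $(a,f^n(a))$ differs from $1$ by an element of positive valuation. Thus $f^n(a)=a$.

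Since $\Per_n(U)$ is finite over $k$, the point $a$ is defined over $k$. As $v(u(x_0)-u(a))>0$, it is the centre of $v$. The bound $m_a\leq K^d$ shows that $\mathfrak m_a^{K^d}$ lies in the ideal of the fixed scheme, so $v(\mathfrak m_a)\geq\eta/K^d$. If $m_a>K$, then \eqref{criterion} gives $v(\psi)\geq\eta/K^d$. This contradicts the hypothesis once $\kappa\geq K^d$.
\end{proof}

Let $P_{n,K}$ be the sum of the $m_a$ over the points $a\in\Per_n(U_0)$ with $m_a\leq K$. Let $U'$ be the open set of Proposition \ref{flat}.

\begin{prop}\label{bounded}
There is a periodic function $c_K:\Z\to\mathbb R_{\geq0}$ such that, for every $\epsilon>0$, we have $|P_{n,K}/\lambda^n-c_K(n)|<\epsilon$ for almost all $n$. If $\Per_{n_1}(U')$ contains a point of multiplicity at most $K$, then $c_K(n_1)>0$.
\end{prop}

\begin{proof}
For a non-zero tuple $\phi$ of rational functions on a variety, let $[\phi]$ be the divisor with $\ord_F[\phi]=-\ord_F(\phi)$ for every prime divisor $F$ on every model. It is base point free. Sums and maxima of such divisors have the same form. The construction commutes with restriction to subvarieties not contained in a suitable proper closed set. Put $[\phi]^+=[1,\phi]$, and take $L=[u]^+$, which is nef and big on $X$.

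Fix $j\in\Z/\mu$ and a large integer $N$. Let $G$ be the closure of $G_{j-N}$ in $U\times U\times\GL_\nu$, with coordinates $(x,y,g)$, and put $e=d+r$. There are only finitely many possible $G$, and all constants below are independent of $N$ and $n$. Put
\[
\delta=u(x)-u(f^N(y)),\qquad\psi=\Psi(x,gA_N(y)).
\]
For $n\equiv j$ with $n>2N$, the variety $G$ contains $\Gamma=\Gamma_{n-N}$, which is birational to $X$. On $\Gamma$ these tuples become $u(x_0)-u(x_n)$ and $\Psi(x_0,A_n(x_0))$. If $\psi$ vanishes on $G$, then $P_{n,K}=0$ by \eqref{criterion}, and we put $c_K(j)=0$. Assume now that it does not.

\emph{Step 1: the divisors.} On a sufficiently high model $Y$ of $G$, define
\begin{gather*}
\Sigma=\sum_{i=0}^N\bigl(L_i(x)+L_i(y)\bigr),\qquad H=\Sigma+[g]^+,\\
S=L_N(x)+L_0(y)+[A_N(x)^{-1}g]^+,\qquad M=[\delta],\qquad E=[\delta]^+-[\delta],\\
Q=\kappa\bigl(\Sigma+[\psi]^+-[\psi]\bigr),\qquad D=\max(E-Q,0).
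\end{gather*}
Here $L_i(x)$ and $L_i(y)$ are the pullbacks of $L_i$ from the two factors. With $D_1=[\delta]^++\kappa[\psi]$ and $D_2=[\delta]+\kappa\Sigma+\kappa[\psi]^+$, we have $D=\max(D_1,D_2)-D_2$. The entries of $A^{\pm1}$ are polynomials in $u$. Hence $S$, $M$, $D_2$ and $\max(D_1,D_2)$ are base point free and at most $CH$.

\emph{Step 2: the count as an intersection number.} On $\Gamma$ we have $L_0+L_n\leq H$ and $A_N(x)^{-1}g=A(x_N)\cdots A(x_{n-N-1})$. So both $S$ and $Q'=\kappa\sum_{N<i<n-N}L_i$ are at most $C\sum_{i=N}^{n-N}L_i$ on $\Gamma$. Lemma \ref{decay} gives
\begin{equation}\label{small}
\Gamma SH^{d-1}\leq C\rho^N\,\Gamma H^d,\qquad\Gamma Q'M^{d-1}\leq C\rho^N\,\Gamma H^d .
\end{equation}
We claim that
\begin{equation}\label{sandwich}
\Gamma(D-Q')M^{d-1}\leq P_{n,K}\leq\Gamma DM^{d-1}.
\end{equation}
Work on a high model of $\Gamma$, where $M$ is nef and $0\leq D\leq E$. Above a neighbourhood of a point $a\in\Per_n(U)$ with $m_a\leq K$, we have $Q=0$ and $D=E=-M$. By \eqref{samuel}, the prime divisors above $a$ contribute $m_a$ to both $DM^{d-1}$ and $EM^{d-1}$. This proves the upper bound. If $\ord_F(D-Q')>0$, then $\ord_F$ satisfies the hypothesis of Lemma \ref{closing}, so $F$ lies above such a point. This proves the lower bound.

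\emph{Step 3: degrees on $Y$.} Let $\Theta=L_0(x)^{d-s}L_N(y)^s$, so that $\Gamma\Theta=\deg_s(f^n)$. Put
\[
\vartheta=\max\Bigl(1,\ \lambda^{-2N}\bigl((L_0+\dots+L_N)^d\bigr)^2\Bigr)=\exp(o(N)).
\]
We have
\begin{equation}\label{volume}
S^e\Theta\geq\deg_s(f^N)^2\geq C^{-1}\lambda^{2N},\qquad H^{d+e}\leq C\vartheta\lambda^{2N}.
\end{equation}
For the first inequality, keep only the term $L_N(x)^sL_0(y)^{d-s}([A_N(x)^{-1}g]^+)^r$ of $S^e$. Its last factor has degree at least one on the generic fibre of $G\to X\times X$.

For the second, let $X_N$ be a model of $X$ carrying $L_0,\dots,L_N$. Then $H$ is nef on $X_N\times X_N\times\mathbb P^{\nu^2}$, with top self-intersection at most $C\vartheta\lambda^{2N}$. The variety $G$ is defined by polynomials of bounded degree in $u(x),u(y),g$, and these are sections of $CH$. We can thus descend from the ambient variety to $G$ by a chain of subvarieties, each a component of the divisor of such a section on the preceding one. Each step multiplies the $H$-degree by at most $C$.

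\emph{Step 4: the limit.} Apply Lemma \ref{equidistribution} with $\lceil\rho^{-N/2}\rceil S$ in place of $S$. By \eqref{small} and \eqref{volume}, its hypotheses hold with $\epsilon=C\vartheta\rho^{N/2}$. By Lemma \ref{components}, for almost all $n\equiv j$ the variety $\Gamma$ is contained in none of the proper closed sets excluded so far. For these $n$, using \eqref{sandwich} and \eqref{small},
\[
\frac{P_{n,K}}{\Gamma H^d}=\frac{S^eDM^{d-1}}{S^eH^d}+O(\epsilon),\qquad
\frac{\deg_s(f^n)}{\Gamma H^d}=\frac{S^e\Theta}{S^eH^d}+O(\epsilon).
\]
Both main terms are bounded, and the second is at least $(C\vartheta)^{-1}$ by \eqref{volume}. Dividing, we find that for each large $N$ and almost all $n\equiv j$,
\begin{equation}\label{limit}
\frac{P_{n,K}}{\deg_s(f^n)}=\alpha_N+O(\vartheta^3\rho^{N/2}),\qquad\alpha_N=\frac{S^eDM^{d-1}}{S^e\Theta}.
\end{equation}
The left side does not depend on $N$, and the error tends to zero with $N$. So $\alpha_N$ converges to a number $\alpha$, with $|\alpha-\alpha_N|\leq C\vartheta^3\rho^{N/2}$. The first assertion holds with $c_K(j)=\alpha\lim_n\deg_s(f^n)/\lambda^n$.

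\emph{Step 5: positivity.} Let $a\in\Per_{n_1}(U')$ have multiplicity at most $K$. Take $j=n_1$, and let $N$ be a multiple of $n_1$. By Lemma \ref{components}, $G$ contains the point
\[
\xi=\tau_1^N(a,a,A_{n_1}(a))=(a,a,A_N(a)^{-1}A_{n_1}(a)).
\]
Since $A_N(a)$ is a power of $A_{n_1}(a)$, we have $\psi(\xi)=\Psi(a,A_{n_1}(a))\neq0$. In particular Steps 1--4 apply, and $Q=0$ above a neighbourhood of $\xi$.

Let $W$ be a component through $\xi$ of the locus $x=f^N(y)$ in $G$. This locus is locally defined by $d$ equations, so $\dim W\geq d+r$. By Proposition \ref{flat}, the fibre of $G$ over $(a,a)$ has dimension at most $r$. Hence $\dim W=e$, and $W$ dominates $X$ through $y$, with generic fibre of dimension $r$.

Let $Y_1$ be a projective model of $G$, not necessarily normal, which agrees with $G$ near $\xi$ and on which the tuples defining $S$ give morphisms. Let $Y_2\to Y_1$ be the closure of the graph of the map to projective space given by $\delta$. Near $\xi$ this is the blow-up of the ideal $(\delta)$. Its exceptional divisor has a component $F_2$ dominating $W$, and $M$ is ample on the generic fibre of $F_2\to W$. We may assume that $Y$ dominates $Y_2$. A prime divisor of $Y$ above $F_2$ occurs in $D$, because $D=E$ there. Therefore
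\[
S^eDM^{d-1}\geq S^eM^{d-1}F_2\geq S^eW\geq(L_{2N}+L_0)^d\geq C^{-1}\lambda^{2N}.
\]
The third inequality follows as in Step 3, since $L_N(x)=L_{2N}(y)$ on $W$. With \eqref{volume} this gives $\alpha_N\geq(C\vartheta)^{-1}$. Thus $\alpha\geq(C\vartheta)^{-1}-C\vartheta^3\rho^{N/2}$, which is positive for large $N$.
\end{proof}

\begin{thm}\label{main}
There is a continuous function $c:\widehat{\Z}\to\mathbb R_{\geq0}$ with properties \textup{(1)} and \textup{(2)} of Theorem \ref{main_intro}.
\end{thm}

\begin{proof}
Put $P_{n,0}=0$ and $c_0=0$. By Lemma \ref{shrink}, $0\leq c_{K-1}\leq c_K\leq C$ with $C$ independent of $K$. So the series
\[
c=\sum_{K\geq1}\frac{c_K-c_{K-1}}K
\]
converges uniformly, and defines a continuous function on $\widehat{\Z}$ with $c\geq c_K/K$. The same lemma gives, for every $K_0$,
\[
\frac{P_n(f)}{\lambda^n}=\sum_{K\leq K_0}\frac{P_{n,K}-P_{n,K-1}}{K\lambda^n}+O(1/K_0)+o(1).
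\]
Now (1) follows from Proposition \ref{bounded}.

By Lemma \ref{existence}, $U'$ contains a periodic orbit, say of length $n_1$. For every positive multiple $n$ of $n_1$, a point of this orbit has some finite multiplicity $K$ in $\Per_n(U')$. Since $U'$ does not depend on $K$, Proposition \ref{bounded} gives $c(n)\geq c_K(n)/K>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{chebyshev_intro}]
By continuity, $c$ is bounded below by a positive constant on some residue class. A set of Banach density zero cannot contain arbitrarily long runs of consecutive members of that class. Hence $P_n(f)\geq C^{-1}\lambda^n$ on a set of integers with bounded gaps. By Lemma \ref{shrink}, $P_n(f)\leq C\lambda^n$ for all $n$. Finally, the number of isolated orbits of length exactly $n$ is $(P_n(f)+O(\lambda^{n/2}))/n$, and summing gives the bounds for $\pi_f$.
\end{proof}

For self maps of proper schemes, Shuddhodan (\cite{Shu}) counts the periodic points of $f^m\circ\Fr$ and lets $m$ grow to remove the contribution of the Frobenius. The same device now applies to rational maps.

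\begin{cor}\label{twist}
Let $X$ and $f$ be defined over $\F_q$, with $f$ any dominant rational self map, and let $\Fr$ be the geometric Frobenius. For all large $m$,
\[
\limsup_nP_n(f^m\circ\Fr)^{1/n}=\max_iq^i\lambda_i^m .
\]
Consequently $\max_i\lambda_i=\lim_m\limsup_nP_n(f^m\circ\Fr)^{1/mn}$.
\end{cor}

\begin{proof}
The dynamical degrees of $f^m\circ\Fr$ are the numbers $q^i\lambda_i^m$. Two of them agree for at most one value of $m$, so Corollary \ref{chebyshev_intro} applies when $m$ is large.
\end{proof}

The first example shows that the upper limit in Corollary \ref{chebyshev_intro} need not be a limit, even for separable maps.

\begin{ex}\label{additive}
Let $k$ have characteristic $p$, and let $f(x)=x+x^p$ on $\mathbb P^1$, so that $\lambda=p$. Write $n=p^vn'$ with $p\nmid n'$. The additive polynomial $f^n(x)-x$ has degree $p^n$, and its lowest term is $n'x^{p^{p^v}}$. Hence
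\[
P_n(f)=1+p^{\,n-p^v},\qquad c(n)=p^{-p^v}.
\]
In particular $P_n(f)=2$ whenever $n$ is a power of $p$, and $c$ vanishes at $0\in\widehat{\Z}$.
\end{ex}

The second shows that some hypothesis on the dynamical degrees is needed.

\begin{ex}\label{product}
The map $(x,y)\mapsto(x^2,y)$ of $\mathbb P^1\times\mathbb P^1$ has $\lambda_1=\lambda_2=2$, and it has no isolated periodic point.
\end{ex}

The exceptional set in Theorem \ref{main_intro} comes only from part (3) of Lemma \ref{components}. It would be finite for each $\epsilon$ if no proper closed subset of a component $G_j$ contained infinitely many $\Gamma_m$. We have not proved that the exceptional set can be removed in general.

\end{document}
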